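\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}

\renewcommand\AA{{\mathbb A}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\Gm{{\mathbb G}_{\mathrm m}}
\newcommand\CP{{\mathcal P}}
\newcommand\CW{{\mathcal W}}
\newcommand\CX{{\mathcal X}}
\newcommand\CY{{\mathcal Y}}
\newcommand\g{{\mathfrak g}}
\newcommand\bb{{\mathfrak b}}
\newcommand\sse{\subseteq}
\renewcommand\bar{\overline}

\numberwithin{equation}{section}
\theoremstyle{plain}
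\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[A cusp form and unipotent conjugacy]
{A cusp form in the class numbers of Sylow $p$-subgroups of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group with maximal unipotent subgroup $U$, and let $k(U(q))$ be the number of conjugacy classes of the Sylow $p$-subgroup $U(q)$ of $G(q)$. The generalized Higman conjecture predicts that $k(U(q))$ is a polynomial in $q$. We prove that, for a suitable $G$ of classical type, $k(U(q))$ involves the Fourier coefficients of the cusp form $\eta(2z)^{12}$. The conjecture therefore cannot be repaired by imposing congruence or splitting conditions on $q$, by allowing Hecke characters, or by fixing a large characteristic.

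The proof rests on a congruence that holds in every type. Modulo $q-1$, the number of distinguished orbits of a Borel subgroup on the dual of its nilradical is the number of rational points of a projective moduli space of Hodge bundles. The cohomology of this space is pure, so the contribution of one component cannot be cancelled by the others. For symplectic groups of large rank we construct a component whose cohomology contains the cusp form.
\end{abstract}

\maketitle

\section{Introduction}

Let $\U_n(q)$ be the group of upper unitriangular $n\times n$ matrices over $\FF_q$, and write $k(H)$ for the number of conjugacy classes of a finite group $H$. A conjecture going back to G.~Higman \cite{higman} asserts that $k(\U_n(q))$ is a polynomial in $q$ for each $n$. In its generalized form it makes the same assertion for the Sylow $p$-subgroup $U(q)$ of any finite Chevalley group $G(q)$, where $q$ is a power of a good prime $p$. Computer calculations confirm it for $\U_n(q)$ with $n\le 16$ (I.~Pak and A.~Soffer \cite{paksoffer}), and for all simple groups of rank at most $8$ other than $E_8$ (S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle \cite{gmr1,gmr2}).

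The number of $U(q)$-classes in the whole of $G(q)$ is well understood. It is a polynomial for $\GL_n$, by J.~Alperin \cite{alperin}. Goodwin and R\"ohrle \cite{gr} extended this to groups with connected centre, with a dependence on $q$ modulo $3$ in type $E_8$. This suggests that $k(U(q))$ might at worst be polynomial on residue classes. On the other hand, Z.~Halasi and P.~P\'alfy \cite{halasipalfy} found pattern subgroups of $\U_n(q)$ whose class numbers are not polynomial. Pak and Soffer found a non-polynomial summand in an expansion of $k(\U_{59}(q))$, and conjectured that Higman's conjecture is false. The obstacle to a proof along such lines is that one summand may be cancelled by the many others.

In this paper we overcome this obstacle, and show that class numbers of Sylow $p$-subgroups involve a modular form without complex multiplication. Let
\[
f=\eta(2z)^{12}=\sum_{n\ge1}b(n)e^{2\pi i nz},\qquad b(3)=-12,\quad b(5)=54,\quad b(7)=-88,\quad\dots
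\]
be the newform of weight $6$ and level $4$. For any split reductive group $G$ and all large primes $p$, the number $k(U(p))$ is an integral combination of Frobenius traces of irreducible $\ell$-adic Galois representations, and this expression is unique (see \S\ref{s:count}). In Theorem \ref{t:main} we prove that there is a Levi subgroup $G$ of a symplectic group for which it reads
\[
k(U(p))=P(p)\,b(p)+(\text{traces of other representations}),
\]
where $P$ is a non-zero polynomial.

Corollary \ref{c:main} gives the consequences for simple groups. In at least one of the two series $\SL_n$ and $\Sp_{2n}$, and for all large $n$, the class number is not polynomial on Frobenius sets of primes, and in particular not polynomial on residue classes. The generalized conjecture also fails in each sufficiently large characteristic taken separately. Our method does not decide which of the two series is responsible, so it does not settle the conjecture for $\U_n(q)$ itself; see Remark \ref{r:limits}.

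\smallskip

The proof runs as follows. In Section \ref{S:orbits} we write $k(U(q))$ as a sum over Levi subgroups. The term belonging to $G$ counts the distinguished orbits of a Borel subgroup on $\g/\bb$. Modulo $q-1$, only the orbits that are stable under scalars matter, and we identify these with indecomposable parabolic $G$-bundles on the modular curve. Non-abelian Hodge theory then gives Theorem \ref{t:cong}, which is valid in every type: the number of distinguished orbits is congruent to $|Y(\FF_q)|$, where $Y$ is a projective variety with quotient singularities. By purity, a Galois representation occurring in one component of $Y$ cannot cancel. In Section \ref{S:sp} we construct, for a symplectic group, a component of $Y$ that dominates an explicit fivefold, and we find $f$ in the cohomology of this fivefold. The main results are deduced in Section \ref{S:main}.

Several of the ideas have earlier sources. The comparison of indecomposable objects with a pure moduli space is due to W.~Crawley-Boevey and M.~Van den Bergh \cite{cbvdb} for quivers. It was developed for vector bundles in \cite{schiffmann,letellier,dgt}, and for $G$-bundles by K.~Jakob and Z.~Yun \cite{jakobyun}; our \S\ref{s:cong} is a variant of these arguments. In type $A$, a link between parabolic orbits and weighted projective lines of type $(2,3,n)$ is suggested by \cite{klm} together with \cite{ringelzhang}. The quadratic relations between minors in \S\ref{s:root} are of the kind that occur in orthogonal periods of Eisenstein series, cf.\ \cite{chintaoffen}. M.~du~Sautoy \cite{dusautoy} found an elliptic curve in a counting problem for a nilpotent group constructed for that purpose.

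\section{Preliminaries}

\subsection{General notation}

Let $G$ be a split connected reductive group over $\ZZ$, with maximal torus $T$, Borel subgroup $B=TU$, Weyl group $W$ and semisimple rank $r(G)$. We write $\g$ and $\bb$ for the Lie algebras of $G$ and $B$. By a Levi subgroup we mean the centralizer of a subtorus of $T$. We put $k_G(q)=k(U(q))$. This depends only on the root system of $G$, and is multiplicative over its irreducible components.

\subsection{Counting functions and Galois representations}\label{s:count}

A variety $Z$ over $\QQ$ defines a function $q\mapsto|Z(\FF_q)|$ on the powers of all sufficiently large primes. A \emph{counting function} is an integral linear combination of such functions. We identify two counting functions if they agree in all large characteristics. Congruences modulo $q-1$ are always meant in the ring of counting functions.

The classes of a constructible equivalence relation on $Z$, defined over $\QQ$, are in constructible bijection with the points of a variety over $\QQ$. This is elimination of imaginaries for algebraically closed fields \cite{poizat}. Constructible data spread out to $\bar\FF_p$ for large $p$. Hence the number of Frobenius-stable classes is a counting function, which we call the \emph{count} of the set of classes. Suppose that a split torus of dimension $d$ acts constructibly on such a set, with finite stabilizers. Then, by Lang's theorem, the count of the set is $(q-1)^d$ times the count of the set of orbits. In particular,
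\begin{equation}\label{e:loc}
\text{a set with a $\Gm$-action has the same count as its fixed set, modulo $q-1$.}
\end{equation}

Fix a prime $\ell$, and write $H^i_c(Z)$ for $H^i_c(Z_{\bar\QQ},\bar\QQ_\ell)$. By the Grothendieck trace formula and Chebotarev's theorem, sending $|Z(\FF_q)|$ to $\sum_i(-1)^i[H^i_c(Z)]$ defines a ring homomorphism $\psi\mapsto[\psi]$ from counting functions to virtual representations of $\Gal(\bar\QQ/\QQ)$. It is characterized by $\psi(p)=\tr(\Frob_p\mid[\psi])$ for large $p$, where $\Frob_p$ is the geometric Frobenius. For an irreducible representation $\rho$ we put
\[
m_\rho(\psi)=\sum_{j\in\ZZ}\bigl(\text{multiplicity of $\rho(-j)$ in $[\psi]$}\bigr)\,z^j\in\ZZ[z^{\pm1}].
\]
Then $m_\rho(q\psi)=z\,m_\rho(\psi)$. So the value of $m_\rho(\psi)$ at $z=1$ depends only on $\psi$ modulo $q-1$.

Let $\rho_f$ be Deligne's representation \cite{deligne1} with $\tr(\Frob_p\mid\rho_f)=b(p)$. It is two-dimensional and pure of weight $5$, and its Hodge--Tate weights differ by $5$ \cite{faltings}. The form $f$ has no complex multiplication, because its level is $4$ and $b(3)\ne0$. Hence $\rho_f$ is irreducible on every open subgroup \cite{ribet}.

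\subsection{On purity of moduli of Hodge bundles}\label{s:purity}

In this subsection $G$ is semisimple and simply connected, and we work over $\QQ$. Fix $m\ge1$. Let $\CP$ be the quotient stack of $\AA^2\setminus\{0\}$ by $\Gm$, acting on the coordinates $z_2,z_3$ with weights $2m,3m$. For $m=2$ this is the compactified moduli stack of elliptic curves. The function $t=z_2^3/(z_2^3-z_3^2)$ exhibits $\CP$ as a $\mu_m$-gerbe over the projective line with orbifold points of orders $3$ and $2$ at $t=0$ and $t=1$. The point $t=\infty$ is the \emph{cusp}. A \emph{parabolic $G$-bundle} is a $G$-bundle on $\CP$ with a reduction to $B$ over the cusp.

Let $\nu$ be a rational point of the open fundamental alcove, and choose $N\ge7$ with $N\nu\in X_*(T)$. Let $\CX_N$ be the $N$th root stack of $\CP$ at the cusp, and $\Omega$ its canonical bundle. A $G$-bundle on $\CX_N$ has \emph{type $\nu$} if $\mu_N$ acts on its fibre at the cusp through a conjugate of $N\nu$. Bundles of type $\nu$ are equivalent to parabolic $G$-bundles, see \cite{balajiseshadri}. Under this equivalence, Higgs fields $\theta\in H^0(\ad E\otimes\Omega)$ correspond to Higgs fields on $\CP$ with at most a simple pole at the cusp and with residue in the nilradical of the chosen Borel subalgebra. So the stack of Higgs bundles does not depend on $\nu$ and $N$, although stability does.

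A reduction to the maximal parabolic subgroup with fundamental weight $\varpi$ has degree in $\frac1{6m}\ZZ\pm\varpi(w\nu)$ for some $w\in W$. We call $\nu$ \emph{generic} if $\varpi(w\nu)\notin\frac1{6m}\ZZ$ for all $\varpi$ and $w$. Generic points are dense in the alcove. For generic $\nu$ no such reduction has degree zero. Hence semistable Higgs bundles are stable, all connections are irreducible, and both have finite automorphism groups.

\begin{prop}\label{p:hodge}
Let $\nu$ be generic. Let $M_0$ and $M_1$ be the coarse moduli spaces of stable Higgs bundles and of connections of type $\nu$ on $\CX_N$. Let $Y\sse M_0$ be the fixed locus of $\Gm$, which acts by scaling the Higgs field.
\begin{itemize}
\item[(i)] $Y$ is a projective variety over $\QQ$ with quotient singularities. In particular, $H^i(Y)$ is pure of weight $i$.
\item[(ii)] $|M_1(\FF_q)|\equiv|Y(\FF_q)|$ modulo $q-1$.
\end{itemize}
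\end{prop}

\begin{proof}
We use the following results of C.~Simpson for a smooth complex projective variety $Z$. The semistable $G$-bundles with integrable $\lambda$-connection and vanishing rational Chern classes have a quasi-projective moduli space over the $\lambda$-line. This space is homeomorphic over $\CC$ to the product of its zero fibre with $\CC$ (\cite[\S4]{simpson2}, see also \cite{simpson3}). The Hitchin map on the zero fibre is proper, so the $\Gm$-fixed locus is projective (\cite[Thm.~6.11 and \S9]{simpson1}).

These results apply to $\CX_N$ as follows (compare \cite{simpson4}). Over $\CC$, the underlying orbifold of $\CX_N$ is hyperbolic, so it has a finite \'etale cover by a curve. A further \'etale cover of degree $m$ trivializes the gerbe. Thus $\CX_N=[C/\Gamma]$ for a smooth projective curve $C$ and a finite group $\Gamma$. By Serre's construction, there is a simply connected smooth projective variety $Z_0$ on which $\Gamma$ acts freely. The variety $Z=(C\times Z_0)/\Gamma$ is smooth and proper over $\CX_N$, with simply connected fibres. So pull-back identifies the moduli problems for $\CX_N$ and $Z$. Having type $\nu$ is an open and closed condition.

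The stack of stable $\lambda$-connections of type $\nu$ is defined over $\QQ$, and hence so is its coarse space $\pi:M\to\AA^1$. The stack of stable Higgs bundles is smooth, because its obstruction spaces are dual to the spaces of infinitesimal automorphisms. Its $\Gm$-fixed substack $\CY$ is therefore smooth, and its coarse space is $Y$. So $Y$ is projective with quotient singularities, and purity follows from \cite[\S3.3]{deligne3}. This proves (i).

Since $\pi$ is topologically trivial, the sheaves $R^i\pi_!\bar\QQ_\ell$ are lisse on $\AA^1_\QQ$, and so are pulled back from $\operatorname{Spec}\QQ$. Hence $H^i_c(M_1)\cong H^i_c(M_0)$ as Galois modules. Now (ii) follows from \eqref{e:loc}.
\end{proof}

\subsection{Two elementary lemmas}

Let $\Gm$ act on $\g/\bb$ by scalars and trivially on $U$.

\begin{lem}\label{l:torus}
Let $S$ be a subtorus of $T\times\Gm$. Every $S$-stable $U$-orbit in $\g/\bb$ contains $S$-fixed points, and they form a single $C_U(S)$-orbit.
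\end{lem}

\begin{proof}
The stabilizer in $US$ of a point of the orbit maps onto $S$, so it contains a $U$-conjugate of $S$. This gives a fixed point. If $x$ and $ux$ are both fixed, then $S$ and $u^{-1}Su$ are maximal tori of the stabilizer $U_xS$ of $x$. They are conjugate under $U_x$, so $u\in C_U(S)U_x$.
\end{proof}

The second lemma follows by Laplace expansion along the rows, and then the columns, indexed by $J_+$.

\begin{lem}\label{l:det}
Let $A$ be a symmetric matrix indexed by $J_0\sqcup J_-\sqcup J_+$, where $|J_-|=|J_+|=r$. If the blocks $A_{J_+J_+}$ and $A_{J_+J_0}$ vanish, then $\det A=(-1)^r\det(A_{J_-J_+})^2\det(A_{J_0J_0})$.
\end{lem}

\section{Coadjoint orbits and Hodge bundles}\label{S:orbits}

\subsection{Distinguished orbits}

For large $p$, the exponential map identifies the conjugacy classes of $U(q)$ with its adjoint orbits. These are as numerous as the coadjoint orbits, and the coadjoint module is $\g/\bb$. The stabilizers in $U$ are connected. So $k_G$ is the count of the set of $U$-orbits in $\g/\bb$.

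We call a $B$-orbit in $\g/\bb$ \emph{distinguished} if every torus in the stabilizer of one of its points is central in $G$. Let $c_G$ be the count of the set of distinguished orbits.

\begin{lem}\label{l:levi}
Let $L$ run over the Levi subgroups of $G$, and let $\mu$ be the M\"obius function of their poset. Then
\[
k_G=\sum_L(q-1)^{r(L)}c_L\qquad\text{and}\qquad(q-1)^{r(G)}c_G=\sum_L\mu(L,G)\,k_L.
\]
\end{lem}

\begin{proof}
Given a $U$-orbit, let $S$ be the identity component of its stabilizer in $T$, and put $L=C_G(S)$. By Lemma \ref{l:torus}, the orbit meets $(\g/\bb)^S=\mathfrak l/(\mathfrak l\cap\bb)$ in one $(U\cap L)$-orbit, which has the same stabilizer in $T$. So $S=Z(L)^\circ$. Thus the $U$-orbits that give rise to $L$ correspond to the $(U\cap L)$-orbits contained in distinguished orbits for $L$. The torus $T/S$ acts on these with finite stabilizers, so their count is $(q-1)^{r(L)}c_L$. This proves the first formula, and the second follows by M\"obius inversion.
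\end{proof}

\subsection{Conical orbits and parabolic bundles}\label{s:conical}

For the rest of this section $G$ is semisimple and simply connected. For $a\in X_*(T)\otimes\QQ$, let $\g=\bigoplus_{j\in\QQ}\g_j$ be the grading by the eigenvalues of $a$. Let $G_a$ be the centralizer of $a$, and put
\[
B_a=B\cap G_a,\qquad V_a=\g_1/(\g_1\cap\bb).
\]
A $B_a$-orbit in $V_a$ is \emph{distinguished} if its stabilizers contain no non-trivial torus. For such an orbit to exist, the roots $\alpha$ with $\alpha(a)=1$ must span $X^*(T)\otimes\QQ$. Only finitely many $a$ have this property. From now on we choose the integer $m$ of \S\ref{s:purity} so that $ma\in X_*(T)$ for all of them.

A $B$-orbit in $\g/\bb$ is \emph{conical} if it is stable under scalars.

\begin{lem}\label{l:conical}
The distinguished conical $B$-orbits in $\g/\bb$ correspond bijectively to the pairs consisting of an element $a\in\frac1mX_*(T)$ and a distinguished $B_a$-orbit in $V_a$.
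\end{lem}

\begin{proof}
All the $U$-orbits in a $B$-orbit have the same stabilizer in $T\times\Gm$. Let $S$ be its identity component. The $B$-orbit is distinguished and conical if and only if $S$ is one-dimensional and maps onto $\Gm$. In that case the Lie algebra of $S$ is spanned by $(a,-1)$ for a unique $a$, and $(\g/\bb)^S=V_a$. By Lemma \ref{l:torus}, intersection with $V_a$ is a $T$-equivariant bijection from the $S$-stable $U$-orbits to the $(U\cap G_a)$-orbits in $V_a$. The lemma follows.
\end{proof}

A parabolic $G$-bundle is \emph{indecomposable} if its automorphism group contains no non-trivial torus. For $a\in\frac1mX_*(T)$, let $E_a$ be the $G$-bundle on $\CP$ defined by the cocharacter $ma$. For $\xi\in\g_1$, let $E_{a,\xi}$ be $E_a$ with the flag $\exp(\xi)B$ at the cusp $(z_2,z_3)=(1,1)$.

\begin{prop}\label{p:bundles}
Over $\bar\QQ$, the map $(a,\xi)\mapsto E_{a,\xi}$ induces a bijection from the pairs in Lemma \ref{l:conical} to the isomorphism classes of indecomposable parabolic $G$-bundles.
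\end{prop}

\begin{proof}
A $G$-bundle $E$ on $\CP$ is a $\Gm$-equivariant bundle on $\AA^2\setminus\{0\}$. It extends uniquely to $\AA^2$ by \cite[Thm.~6.13]{cts}, and so does its equivariant structure. The fibre at the origin determines a cocharacter $ma$ up to $W$-conjugacy. The scheme of isomorphisms $E_a\to E$ is smooth and affine over $\AA^2$, and has a fixed point over the origin. So it has an equivariant formal section, which is algebraic because the weights on $\AA^2$ are positive. Hence $E\cong E_a$.

An automorphism of $E_a$ is an equivariant map $\AA^2\to G$. Let $R_j$ be the space of polynomials in $z_2,z_3$ of weight $jm$. Then $\Aut(E_a)$ is the semidirect product of $G_a$ and the unipotent group with Lie algebra $\bigoplus_{j>0}\g_j\otimes R_j$. For $j>0$ we have $R_j\neq0$ exactly when $j$ is an integer at least $2$. Let $Q$ be the connected subgroup of $G$ with Lie algebra $\g_0\oplus\g_1\oplus\g_2\oplus\cdots$, and put $Q_2=\exp(\g_2\oplus\g_3\oplus\cdots)$. Then $\Aut(E_a)$ acts on the fibre at the cusp through $G_aQ_2$, with unipotent kernel.

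A parabolic structure on $E_a$ is a $\mu_m$-fixed point of $G/B$. The connected centralizer of the image of $\mu_m$ in $G$ has Lie algebra $\bigoplus_{j\in\ZZ}\g_j$, and $Q$ is a parabolic subgroup of it. By the Bruhat decomposition, the $Q$-orbits of fixed points are those of the points $wB$, where $w\in W$ is taken modulo the Weyl group of $G_a$. So there is exactly one choice of $a$ in its $W$-orbit for which the flag lies in $QB/B$. The parabolic bundles with this $a$ correspond to the double cosets $G_aQ_2\backslash Q/(Q\cap B)$.

Now $Q/Q_2=G_a\ltimes\g_1$, and the image of $Q\cap B$ in this group is $B_a\ltimes(\g_1\cap\bb)$. So the double cosets correspond to the $B_a$-orbits in $V_a$. Moreover, $\Aut(E_{a,\xi})$ maps onto the stabilizer in $B_a$ of the image of $\xi$ in $V_a$, with unipotent kernel. Thus indecomposable bundles correspond to distinguished orbits.
\end{proof}

\subsection{The congruence}\label{s:cong}

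We now combine the previous results.

\begin{thm}\label{t:cong}
Let $G$ be split, semisimple and simply connected. Let $\nu$ be generic, and let $Y$ be the projective variety of Proposition \ref{p:hodge}. Then
\[
c_G(q)\equiv|Y(\FF_q)|\pmod{q-1}.
\]
\end{thm}

\begin{proof}
By \eqref{e:loc}, Lemma \ref{l:conical} and Proposition \ref{p:bundles}, $c_G$ is congruent to the count of the indecomposable bundles of type $\nu$ on $\CX_N$. By Proposition \ref{p:hodge}(ii), it suffices to compare this count with $|M_1(\FF_q)|$.

We first show that a bundle $E$ of type $\nu$ has a connection if and only if it is indecomposable. A non-trivial torus in $\Aut(E)$ gives a reduction of $E$ to a maximal proper Levi subgroup. A connection on $E$ would project to one on this reduction. The reduction would then have degree zero, contrary to the genericity of $\nu$.

Conversely, if $E$ is indecomposable, then every section of $\ad E$ is nilpotent. The obstruction to a connection lies in $H^1(\ad E\otimes\Omega)$, which is dual to $H^0(\ad E)$ through the Killing form. The Atiyah class of a vector bundle pairs to zero with every nilpotent endomorphism \cite[Prop.~18]{atiyah}. Applying this to the pull-back of $\ad E$ to the curve $C$ shows that the obstruction vanishes.

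For indecomposable $E$, the connections form an affine space under $H^0(\ad E\otimes\Omega)$. The group $\Aut(E)$ has unipotent identity component, and it acts on this space with finite stabilizers. After stratifying the finitely many families $E_{a,\xi}$, these affine spaces and groups form smooth families over $\QQ$, and the whole description spreads out to large characteristic.

By Lang's theorem, a Frobenius-stable class contains a bundle $E=E_{a,\xi}$ defined over $\FF_q$. Every form of the affine space of connections has $q^{h^0(\ad E\otimes\Omega)}$ points, and every form of $\Aut(E)^\circ$ has $q^{h^0(\ad E)}$ points. Averaging over the twists by the component group, we see that $M_1$ has $q^{e}$ rational points over $E$, where
\[
e=h^0(\ad E\otimes\Omega)-h^0(\ad E)\ge0.
\]
Since $e$ is a constructible function and $q^e\equiv1$, the theorem follows.
\end{proof}

\begin{cor}\label{c:nocancel}
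If an irreducible representation $\rho$ is a constituent of $H^i(Y)$ for some $i$, then $m_\rho(k_L)\ne0$ for some Levi subgroup $L$ of $G$.
\end{cor}

\begin{proof}
By purity, Tate twists of $\rho$ occur in the cohomology of $Y$ only in degrees of the same parity as $i$. So they all occur with the same sign. By Theorem \ref{t:cong}, $m_\rho(c_G)$ is non-zero at $z=1$. Lemma \ref{l:levi} now gives $\sum_L\mu(L,G)\,m_\rho(k_L)=(z-1)^{r(G)}m_\rho(c_G)\ne0$.
\end{proof}

\section{Hodge bundles for symplectic groups}\label{S:sp}

In this section we show that $\rho_f$ occurs in $H^5(Y)$ for a symplectic group. We put
\[
h=22000,\qquad n_0=136h,\qquad\epsilon=\tfrac1{100},
\]
and fix a multiple $N$ of $200$ with $16h/N<\epsilon/4$.

\subsection{Quadratic flags}\label{s:flags}

All our bundles are pulled back to $\CX_N$ from the line with orbifold points of orders $3$, $2$, $N$ at $t=0,1,\infty$. Let $F$ be a field of characteristic zero and $K=F(t)$. Write $v$ both for a closed point of $\PP^1_F$ and for its valuation, and let $o_v$ be its orbifold order.

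A vector bundle on this orbifold is a $K$-vector space with, for each $v$, a valuation $w_v$ with values in $\frac1{o_v}\ZZ$ on its completion at $v$. The valuations are required to be standard for almost all $v$. Given a complete flag of subbundles, each completion has an \emph{adapted basis} $u_1,u_2,\dots$. This is a basis whose initial segments span the flag, and for which $w_v(\sum c_iu_i)=\min_i(v(c_i)+w_v(u_i))$. The classes of the $w_v(u_i)$ modulo $\ZZ$ are the \emph{local weights}. They are locally constant in families.

The rational section $dt/(t-1)$ of $\Omega$ has valuations
\[
\omega_0=\tfrac23,\qquad\omega_1=-\tfrac12,\qquad\omega_\infty=-\tfrac1N,\qquad\omega_v=0\ \text{otherwise}.
\]
So $\kappa=\deg\Omega=\frac16-\frac1N$, which exceeds $\frac17$.

A \emph{quadratic flag} is a bundle $\CW$ of rank $16$, with a complete flag of subbundles $\CW_i$ and a morphism $S:\Sym^2\CW\to\Omega$. Writing $S=s\,dt/(t-1)$, the condition on the symmetric form $s$ is
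\begin{equation}\label{e:form}
v(s(u,u'))+\omega_v\ge w_v(u)+w_v(u').
\end{equation}
The determinant $\Delta_i$ of $S$ on $\CW_i$ is a section of $(\det\CW_i)^{-2}\otimes\Omega^i$. If $g_i$ is the $i$th leading minor of $s$ in an adapted basis at $v$, then
\begin{equation}\label{e:ord}
\ord_v\Delta_i=v(g_i)+i\,\omega_v-2\sum_{j\le i}w_v(u_j).
\end{equation}

We now construct quadratic flags over $\bar\QQ$. Let $x_2,\dots,x_6\in\bar\QQ\setminus\{0,1\}$ be distinct. Put
\[
\varphi_i=t-x_i\quad(i=2,4,5,6),\qquad\varphi_3=(t-1)(t-x_3),\qquad\varphi_{10}=\varphi_{14}=t,
\]
and $\varphi_i=1$ for the other $i$ with $0\le i\le16$. Let $d_i=\varphi_i/\varphi_{i-1}$. Give $K^{16}$ the standard flag, and the diagonal form with $s(e_i,e_i)=d_i$. For $\iota=0,1$, let $I_\iota$ be the increasing sequence of the indices $i$ for which the valuation of $d_i$ at $\infty$ has parity $\iota$. Thus
\[
I_0=(1,5,6,8,9,12,13,16),\qquad I_1=(2,3,4,7,10,11,14,15).
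\]
We choose disjoint \emph{pairs} of indices at the following points, and none elsewhere.
\[
\begin{array}{l|l}
v=x_i&(i,i+1)\\
v=1&(1,2),\ (3,4),\ \dots,\ (15,16)\\
v=0&(1,2),\ (4,5),\ (7,8),\ (10,11),\ (14,15)\\
v=\infty&\text{the $r$th and $(9-r)$th terms of $I_\iota$, for $1\le r\le4$ and $\iota=0,1$}
\end{array}
\]
For each pair $(i,j)$ at $v$, the valuations $v(d_i)$ and $v(d_j)$ have the same parity. So $e_i$ and $e_j$ span a hyperbolic plane over the completion $K_v$. We define $w_v$ by giving an adapted basis and its valuations.

Let $v\ne\infty$. If $i$ is unpaired, then $v(d_i)=0$, and we put $u_i=e_i$ with valuation $\omega_v/2$. If $(i,j)$ is a pair, then $v(d_i)\in\{0,1\}$. We put $u_i=e_i$, and let $u_j$ be an isotropic vector of the plane with $s(u_i,u_j)=1$. These two vectors are given the valuations $0$ and $\omega_v$. The vector $u_i$ receives the smaller of these numbers if $v(d_i)=0$, and the larger if $v(d_i)=1$.

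Let $v=\infty$, and let $(i,j)$ consist of the $r$th and $(9-r)$th terms of $I_\iota$, with $r\le 4$. Let $u_i$ be a multiple of $e_i$ with $v(s(u_i,u_i))=\iota$. Let $u_j$ be an isotropic vector of the plane with $v(s(u_i,u_j))=\iota$. We put
\begin{equation}\label{e:weights}
w_\infty(u_i)=\tfrac\iota2-r\epsilon,\qquad w_\infty(u_j)=\tfrac\iota2+(r-\tfrac12)\epsilon.
\end{equation}

In these bases $s$ is an orthogonal sum of blocks of size $1$ or $2$, and \eqref{e:form} holds in each block. So we have a quadratic flag $\CW(x)$. The orders are given by \eqref{e:ord}. For $v\ne\infty$ we have $\ord_v\Delta_i=0$ unless $i$ is the first member of a pair. In that case the order is $1$ at $x_i$, is $\frac12$ at $t=1$, and is $\frac13$ or $\frac23$ at $t=0$. At the cusp $0\le\ord_\infty\Delta_i\le40\epsilon$. In particular, all the orders at $0,1,\infty$ are less than $1$. The local weights and the orders at these three points do not depend on $x$.

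We call a quadratic flag over $F$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item At $0,1,\infty$, its local weights and the orders of its $\Delta_i$ are those of $\CW(x)$.
\item The only other zeros of the $\Delta_i$ are one simple zero $x_i\in F$ of $\Delta_i$ for each $i$ with $2\le i\le6$, and these five points are distinct.
\end{itemize}
Admissibility is an open condition in families. Indeed, the orders at $0,1,\infty$ are non-negative and upper semicontinuous, and by \eqref{e:ord} they are locally constant modulo $\ZZ$. So they are locally constant where they are less than $1$. The number of remaining zeros of $\Delta_i$ is then determined by the degree of $\CW_i$.

\subsection{A square root}\label{s:root}

The pairs in \S\ref{s:flags} were chosen so that the next proposition holds.

\begin{prop}\label{p:square}
For every admissible quadratic flag over $F$, the element
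\[
\Phi(x)=x_2x_3x_5x_6\,(1-x_2)(1-x_4)(1-x_6)\,(x_3-x_2)(x_3-x_4)(x_5-x_4)(x_5-x_6)
\]
is a square in $F$.
\end{prop}

\begin{proof}
Diagonalize $s$ over $K$ compatibly with the flag, with entries $D_1,\dots,D_{16}$. At each $v$ we have $D_i=g_i/g_{i-1}$ up to a square in $K_v$. By \eqref{e:ord} and admissibility, $v(D_i)\equiv v(d_i)$ modulo $2$ for all $v$. So we may assume that $D_i=\gamma_id_i$ with $\gamma_i\in F^\times$. We scale the adapted bases so that their valuations are those in \S\ref{s:flags}.

We claim that $-D_iD_{i+1}$ is a square in $K_v$ for each pair $(i,i+1)$ at a point $v\ne\infty$. At $v=x_i$, the orthogonal complement of $\CW_{i-1}$ in $\CW_{i+1}$ is a unimodular plane. Its reduction has an isotropic line, because $\Delta_i$ vanishes at $v$. This gives the claim.

Now let $v=0$ or $1$. Let $J_0$ be the set of unpaired indices. Let $J_-$ and $J_+$ be the sets of paired indices with the smaller and the larger valuation. By \eqref{e:form}, the Gram matrix of $s$ is integral, and its blocks $J_+J_+$ and $J_+J_0$ vanish in the residue field. Each of the sets $\{1,\dots,i-1\}$ and $\{1,\dots,i+1\}$ has equally many elements in $J_-$ and $J_+$, and they have the same elements in $J_0$. The minors $g_{i-1}$ and $g_{i+1}$ are units by \eqref{e:ord}. The claim follows from Lemma \ref{l:det} and Hensel's lemma.

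Next let $v=\infty$, and write $\iota_i=\iota$ for $i\in I_\iota$. Multiply the $(i,j)$ entry of the Gram matrix by $t^{(\iota_i+\iota_j)/2}$. By \eqref{e:form} and \eqref{e:weights}, the result has entries in $F[[t^{-1/2}]]$. Its reduction is the direct sum of two $8\times8$ matrices, indexed by $I_0$ and $I_1$. In each of them the entry in position $(r,r')$ vanishes if $r,r'\ge5$, and also if $r\ge5$ and $r'\le8-r$.

Fix $\iota$, and let $\bar g_0=1,\bar g_1,\dots,\bar g_8$ be the leading minors of the matrix indexed by $I_\iota$. They are non-zero, by \eqref{e:ord} and admissibility. For $5\le r\le8$, apply Lemma \ref{l:det} with
\[
J_0=\{1,\dots,8-r\},\qquad J_-=\{9-r,\dots,4\},\qquad J_+=\{5,\dots,r\}.
\]
It shows that $(-1)^r\bar g_r\bar g_{8-r}$ is a square. Hence $\bar g_1\bar g_2\bar g_3\bar g_5\bar g_6\bar g_7\bar g_8$ is a square. If $i$ is the $r$th term of $I_\iota$, then the leading coefficient $\gamma_i$ of $D_i$ is $\bar g_r/\bar g_{r-1}$ up to a square. Taking $r=1,3,6,8$ in both sequences, we conclude that
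\begin{equation}\label{e:cusp}
\gamma_1\gamma_6\gamma_{12}\gamma_{16}\cdot\gamma_2\gamma_4\gamma_{11}\gamma_{15}\quad\text{is a square in $F$.}
\end{equation}

Finally, we evaluate $-D_iD_{i+1}$ at $v$ for nine of the pairs. By the claim, the following are squares in $F$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l}
v=1&-\gamma_3\gamma_4(1-x_4)/(1-x_2),\quad-\gamma_7\gamma_8/(1-x_6),\quad-\gamma_{11}\gamma_{12},\quad-\gamma_{15}\gamma_{16}\\
v=0&\gamma_1\gamma_2x_2,\quad\gamma_4\gamma_5x_5/x_3,\quad\gamma_7\gamma_8/x_6\\
v=x_3&-\gamma_3\gamma_4(x_3-x_4)/(x_3-x_2)\\
v=x_5&-\gamma_5\gamma_6(x_5-x_6)/(x_5-x_4)
\end{array}
\]
In the product of these nine elements with \eqref{e:cusp}, each $\gamma_i$ occurs an even number of times. What remains is $\Phi(x)$, up to a square.
\end{proof}

\subsection{Stability}\label{s:stable}

A quadratic flag gives a Higgs bundle for $\Sp_{2n_0}$ as follows. For $0\le j<16h$, put $i(j)=16-\lfloor j/h\rfloor$ and
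\[
V_j=\CW_{i(j)}\otimes\Omega^j,\qquad V=\bigoplus_j\,(V_j\oplus V_j^*).
\]
Give $V$ its natural symplectic form. The Higgs field $\theta$ consists of the inclusions $V_j\to V_{j-1}\otimes\Omega$, the map $S:V_0\to V_0^*\otimes\Omega$, and the negatives of the transposed inclusions. It lowers the evident grading of $V$ by one. So $(V,\theta)$ is a system of Hodge bundles, and its class is fixed by scaling.

\begin{lem}\label{l:stable}
The Higgs bundle attached to $\CW(x)$ is stable. That is, every non-zero $\theta$-invariant isotropic subbundle $V'$ of $V$ has negative degree.
\end{lem}

\begin{proof}
Passing to the associated graded subsheaf and saturating, we may assume that $V'$ is graded. Identify the generic fibres of $\CW_i$ and $\CW_i^*$ by means of $s$, and let $\pi_i$ be the orthogonal projection onto this space. Then $V'\cap V_j$ and $V'\cap V_j^*$ are given by subspaces $A_j$ and $A_j'$ of the generic fibre of $\CW_{i(j)}$. Invariance under $\theta$ means that
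\[
A_{j+1}\sse A_j,\qquad A_0\sse A_0',\qquad\pi_{i(j+1)}A_j'\sse A_{j+1}'.
\]
Hence $A_j\sse A_j'$ for all $j$. Isotropy gives $s(A_0,A_0)=0$. Put $\delta_j=\dim A_j'-\dim A_j\ge0$. On each of the sixteen intervals $lh\le j<(l+1)h$, the sequence $\delta_j$ is non-decreasing.

The degree $i\kappa-2\deg\CW_i$ of the divisor of $\Delta_i$ lies between $0$ and $4$, so $|\deg(\CW_i/\CW_{i-1})|\le3$. Hence every subbundle of $\CW_i$ or $\CW_i^*$ has degree at most $48$, and
\begin{equation}\label{e:deg}
\deg V'\le\sum_{j\,:\,A_j'\ne0}(96-j\kappa\delta_j).
\end{equation}
If $\delta_{lh}>0$ for some $l$, this is at most $96\cdot16h-\kappa h(h-1)/2$, which is negative by the choice of $h$.

Otherwise $\pi_{16-l}A_0\sse A'_{lh}=A_{lh}\sse A_0$ for $0\le l\le15$. So $A_0$ is spanned by some of the vectors $e_i$. As $A_0$ is isotropic, it is zero. Then $A_j=0$ and $\delta_j=\dim A_j'$ for all $j$. In each interval the indices $j$ with $A_j'\ne0$ form a final segment. If this segment is not empty, its mean is at least $(h-1)/2>96/\kappa$. So \eqref{e:deg} is again negative.
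\end{proof}

Let $X\sse\AA^6$ be the fivefold $y^2=\Phi(x)$.

\begin{prop}\label{p:dominate}
Let $G=\Sp_{2n_0}$. For a suitable generic $\nu$, there is a connected component $Y_0$ of $Y$ with a dominant rational map to $X$ defined over $\QQ$.
\end{prop}

\begin{proof}
The $32$ numbers $\pm w_\infty(u_i)$ given by \eqref{e:weights} are multiples of $\epsilon/2$ and are distinct modulo $\ZZ$. The local weights of $V$ at the cusp have the form $\pm(w_\infty(u_i)-j/N)$ with $0\le j<16h$. By the choice of $N$ they are also distinct. So $V$ has type $\nu_0$, for a point $\nu_0$ of the open alcove that does not depend on $x$.

The degrees in Lemma \ref{l:stable} lie in $\frac1{6N}\ZZ$, so they are at most $-\frac1{6N}$. Replacing $\nu_0$ by $\nu$ changes each of them by a signed sum of distinct coordinates of $\nu-\nu_0$. So we can choose a generic $\nu$ near $\nu_0$ for which the Higgs bundles attached to all the $\CW(x)$ are still stable. They are then points of the fixed stack $\CY$. By \S\ref{s:purity}, we may continue to regard the points of $\CY$ as Higgs bundles of type $\nu_0$ on $\CX_N$.

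The grading of a stable system of Hodge bundles is unique. Its deformations in $\CY$ are governed by the weight zero part of the deformation complex, so they are the graded deformations. Hence the stable systems with the same ranks as $V$ form an open substack of $\CY$. We impose three further open conditions:
\begin{itemize}
\item the generic stabilizer $\mu_m$ acts trivially;
\item the maps $V_j\to V_{j-1}\otimes\Omega$ are injective on all fibres, so that the system comes from a quadratic flag;
\item this quadratic flag is admissible.
\end{itemize}
We obtain an open substack $\CY^\circ$, defined over $\QQ$, whose coarse space $Y^\circ$ is open in $Y$. The zeros $x_2,\dots,x_6$ define a morphism $Y^\circ\to\AA^5$, which is dominant by the construction of $\CW(x)$. Let $Y_0$ be an irreducible component of $Y$ such that $Y_0\cap Y^\circ$ dominates $\AA^5$. It is a connected component, because $Y$ is normal.

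The generic point of $Y_0$ lifts to $\CY^\circ$ over a field $F$ in which $\QQ(Y_0)$ is algebraically closed. To see this, add a frame of the fibre of $V$ at $t=-1$. This removes the automorphisms, and the resulting space has geometrically irreducible fibres over $Y^\circ$. By Proposition \ref{p:square}, $\Phi(x)$ is a square in $F$, and therefore in $\QQ(Y_0)$. A square root of it gives the required rational map.
\end{proof}

\subsection{Rational points of the fivefold}\label{s:fivefold}

Let $p$ be an odd prime and $\chi$ the quadratic character of $\FF_p$. For $c\in\FF_p\setminus\{0,1\}$, let $a_c$ be the trace of Frobenius of the elliptic curve $y^2=(u-1)(u^2-c)$. S.~Ahlgren, K.~Ono and D.~Penniston \cite[Thm.~2.1]{aop} proved that, for $\lambda\ne0,-1$,
\begin{equation}\label{e:aop}
\sum_{u,w\in\FF_p}\chi\bigl(uw(u+1)(w+1)(u+\lambda w)\bigr)=\chi(\lambda+1)\,(a_c^2-p),\qquad\text{where }c=\frac1{\lambda+1}.
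\end{equation}

\begin{lem}\label{l:X}
The part of odd weight in $\sum_i(-1)^i[H^i_c(X)]$ is $-[\rho_f]$.
\end{lem}

\begin{proof}
Put $\Sigma(z)=\sum_{u,w}\chi\bigl(u(1-u)w(w-u)(w-z)\bigr)$. Taking $z=x_4$, we get
\[
|X(\FF_p)|=p^5+\sum_z\chi(1-z)\,\Sigma(z)^2.
\]
Direct summation gives $\Sigma(0)=\chi(-1)$. For $z\ne0$, the substitution $(u,w)\mapsto(-u,-zw)$ shows that $\Sigma(z)$ is $\chi(-1)$ times the left side of \eqref{e:aop} with $\lambda=-z$. Therefore
\[
|X(\FF_p)|-p^5-1=\sum_{c\ne0,1}\chi(c)(a_c^2-p)^2=\sum_{\sigma\ne0,\pm1}(a_{\sigma^2}^2-p)^2-\sum_{c\ne0,1}(a_c^2-p)^2.
\]
If $H$ is the first cohomology of the elliptic curve, then $(a_c^2-p)^2$ is the trace of Frobenius on
\[
\Sym^2H\otimes\Sym^2H=\Sym^4H\oplus(\Sym^2H)(-1)\oplus\bar\QQ_\ell(-2).
\]
This is unchanged by quadratic twists.

The parameter $\sigma$ is a coordinate on the modular curve $X(2)$, with cusps $0,\pm1$. The parameter $c$ is a coordinate on $X_0(2)$, with cusps $0,1$. The cusps, the omitted points $\sigma=\infty$ and $c=\infty$, and the constant summand contribute terms of even weight. By \cite{deligne1}, the remaining terms in the two sums are the negatives of the traces on the representations attached to the cusp forms of weights $6$ and $4$, for $\Gamma(2)$ and $\Gamma_0(2)$ respectively. Of these four spaces only $S_6(\Gamma(2))$ is non-zero. It is spanned by $\eta(z)^{12}$, and its representation is $\rho_f$; see also \cite{ahlgren}.
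\end{proof}

\begin{prop}\label{p:H5}
For $G=\Sp_{2n_0}$ and $\nu$ as in Proposition \ref{p:dominate}, the representation $\rho_f$ is a constituent of $H^5(Y)$.
\end{prop}

\begin{proof}
The Hodge--Tate weights of $\rho_f$ differ by $5$. So no Tate twist of $\rho_f$ occurs in the cohomology of a variety of dimension at most $4$, or in $H^3$ of a smooth projective variety.

Let $\tilde X$ be a smooth projective model of $X$. By Lemma \ref{l:X} and the first of these facts, $\rho_f$ occurs in $H^5(\tilde X)$. Choose a projective resolution $\tilde Y\to Y_0$ on which the rational map to $\tilde X$ becomes a morphism. This morphism is surjective, so $H^5(\tilde X)$ embeds in $H^5(\tilde Y)$.

Let $O\sse Y_0$ be a dense affine open set over which the resolution is an isomorphism, and let $D$ be a resolution of the divisor $\tilde Y\setminus O$. The kernel of $H^5(\tilde Y)\to H^5(O)$ is a quotient of $H^3(D)(-1)$, by \cite[Cor.~8.2.8]{deligne2}. So $\rho_f$ occurs in the part of $H^5(O)$ of weight $5$. Since $Y_0$ has quotient singularities, it satisfies Poincar\'e duality. Hence $H^6_{Y_0\setminus O}(Y_0)$ has weights at least $6$, and $H^5(Y_0)$ maps onto that part of $H^5(O)$.
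\end{proof}

\section{Conjugacy classes in Sylow $p$-subgroups}\label{S:main}

We can now prove the principal result of the paper.

\begin{thm}\label{t:main}
There is a split connected reductive group $G$, which is a Levi subgroup of $\Sp_{2n_0}$, and a non-zero polynomial $P(z)\in\ZZ[z]$ with the following property. For all sufficiently large primes $p$, the number of conjugacy classes of a Sylow $p$-subgroup $U(p)$ of $G(p)$ is
\[
k(U(p))=P(p)\,b(p)+\sum_{i=1}^sm_i\tr(\Frob_p\mid\rho_i).
\]
Here $b(p)$ is the $p$th Fourier coefficient of $\eta(2z)^{12}$, the $m_i$ are integers, and the $\rho_i$ are irreducible $\ell$-adic Galois representations, none of which is a Tate twist of $\rho_f$.
\end{thm}

\begin{proof}
By Proposition \ref{p:H5} and Corollary \ref{c:nocancel}, we have $P=m_{\rho_f}(k_G)\ne0$ for some Levi subgroup $G$ of $\Sp_{2n_0}$. The Hodge--Tate weights show that $\rho_f(-j)$ can occur in the cohomology of a variety only if $j\ge0$. So $P\in\ZZ[z]$. The formula is the decomposition of $[k_G]$ into irreducible representations.
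\end{proof}

A function $\psi$ on primes is \emph{polynomial on Frobenius sets} if there is a finite Galois extension of $\QQ$, and a polynomial $P_C$ for each conjugacy class $C$ of its Galois group, such that $\psi(p)=P_C(p)$ for almost all $p$ with $\Frob_p\in C$. This includes the functions that are polynomial on residue classes. A Galois representation is \emph{potentially abelian} if it is a sum of characters on some open subgroup. Examples are Artin representations, Tate twists of them, and the representations attached to algebraic Hecke characters.

\begin{cor}\label{c:main}
\begin{itemize}
\item[(i)] For at least one of the series $G_n=\SL_n$ and $G_n=\Sp_{2n}$, and for all sufficiently large $n$, the class $[k_{G_n}]$ has a constituent that is not potentially abelian. In particular, $p\mapsto k_{G_n}(p)$ is not polynomial on Frobenius sets.
\item[(ii)] For every sufficiently large prime $p$ there is a group $G=\SL_n$ or $\Sp_{2n}$, with $n\le n_0$, such that for no $d\ge1$ is $k_G(q)$ given by a polynomial in $q$ on the powers $q$ of $p^d$.
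\end{itemize}
\end{cor}

\begin{proof}
(i). The class number in Theorem \ref{t:main} is a product of class numbers from the two series. The potentially abelian representations span a subring, which does not involve $\rho_f$ or its twists. So in one of the series there is an index $n_1$, and an irreducible $\rho$ that is not potentially abelian, with $m_\rho(k_{G_{n_1}})\ne0$. Choose $j$ such that $(z-1)^j$ does not divide this Laurent polynomial.

The roots of a Levi subgroup of $G_n$ of semisimple rank less than $j$ involve fewer than $2j$ of the $n$ standard coordinates. Grouping the terms of Lemma \ref{l:levi} by the set of coordinates involved, we obtain
\[
k_{G_n}\equiv\sum_{s<2j}\binom ns\psi_s\pmod{(q-1)^j},
\]
where the counting functions $\psi_s$ do not depend on $n$. So the image of $m_\rho(k_{G_n})$ in the free abelian group $\ZZ[z^{\pm1}]/(z-1)^j$ is a polynomial function of $n$. It is non-zero at $n_1$, and hence for all large $n$.

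If $k_{G_n}$ were polynomial on Frobenius sets, then by Chebotarev's theorem the character of $[k_{G_n}]$ would be a linear combination of characters of Tate twists of Artin representations. This contradicts the linear independence of irreducible characters.

(ii). Let $p$ be so large that Lemma \ref{l:levi} and Theorem \ref{t:cong} hold in characteristic $p$ for $\Sp_{2n_0}$, and that the reduction of $Y$ is pure and has the same Betti numbers as $Y$. Suppose that each of the finitely many groups in question has a polynomial class number on the powers of $p^d$ for some $d$. We may take the same $d$ for all of them.

On the powers $q=p^{de}$, a counting function has a unique expression $\sum_\alpha m_\alpha\alpha^e$, where the $\alpha$ are Weil numbers relative to $p^d$. Put $c=c_{\Sp_{2n_0}}$. By Lemma \ref{l:levi}, no $\alpha$ of odd weight occurs in $(q-1)^{n_0}c$, and so none occurs in $c$. The sum of the $m_\alpha$ over the $\alpha$ of odd weight vanishes on multiples of $q-1$. By Theorem \ref{t:cong}, it therefore vanishes for $|Y(\FF_q)|$. But by purity it equals $-\sum_{i\text{ odd}}\dim H^i(Y)$, which is non-zero by Proposition \ref{p:H5}.
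\end{proof}

\begin{rem}\label{r:limits}
The proof places $\rho_f$ in the count $c_G$ of distinguished orbits for the symplectic group itself. The passage from $c_G$ to class numbers in Lemma \ref{l:levi} also involves general linear Levi factors, and we have not excluded a cancellation between these and the symplectic term. This is why Corollary \ref{c:main} does not specify the series. In particular, if Higman's original conjecture for $\U_n(q)$ is true, then part (i) holds for $\Sp_{2n}$. We have made no attempt to minimize $n_0$, and we obtain no counterexample in type $E_8$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ahlgren} S.~Ahlgren, \emph{The points of a certain fivefold over finite fields and the twelfth power of the eta function}, Finite Fields Appl. \textbf{8} (2002), 18--33.

\bibitem{aop} S.~Ahlgren, K.~Ono and D.~Penniston, \emph{Zeta functions of an infinite family of $K3$ surfaces}, Amer. J. Math. \textbf{124} (2002), 353--368.

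\bibitem{alperin} J.~L.~Alperin, \emph{Unipotent conjugacy in general linear groups}, Comm. Algebra \textbf{34} (2006), 889--891.

\bibitem{atiyah} M.~F.~Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. \textbf{85} (1957), 181--207.

\bibitem{balajiseshadri} V.~Balaji and C.~S.~Seshadri, \emph{Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface}, J. Algebraic Geom. \textbf{24} (2015), 1--49.

\bibitem{chintaoffen} G.~Chinta and O.~Offen, \emph{Orthogonal period of a $\GL_3(\ZZ)$ Eisenstein series}, Representation theory, complex analysis, and integral geometry, Birkh\"auser, 2012, 41--59.

\bibitem{cts} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979), 105--134.

\bibitem{cbvdb} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. \textbf{155} (2004), 537--559.

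\bibitem{deligne1} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp.~355, Lecture Notes in Math. \textbf{179}, Springer, 1971, 139--172.

\bibitem{deligne2} \bysame, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem{deligne3} \bysame, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{dgt} G.~Dobrovolska, V.~Ginzburg and R.~Travkin, \emph{Moduli spaces, indecomposable objects and potentials over a finite field}, arXiv:1612.01733.

\bibitem{dusautoy} M.~du~Sautoy, \emph{A nilpotent group and its elliptic curve: non-uniformity of local zeta functions of groups}, Israel J. Math. \textbf{126} (2001), 269--288.

\bibitem{faltings} G.~Faltings, \emph{Hodge--Tate structures and modular forms}, Math. Ann. \textbf{278} (1987), 133--149.

\bibitem{gmr1} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{Calculating conjugacy classes in Sylow $p$-subgroups of finite Chevalley groups of rank six and seven}, LMS J. Comput. Math. \textbf{17} (2014), 109--122.

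\bibitem{gmr2} \bysame, \emph{On the coadjoint orbits of maximal unipotent subgroups of reductive groups}, Transform. Groups \textbf{21} (2016), 399--426.

\bibitem{gr} S.~M.~Goodwin and G.~R\"ohrle, \emph{Rational points on generalized flag varieties and unipotent conjugacy in finite groups of Lie type}, Trans. Amer. Math. Soc. \textbf{361} (2009), 177--206.

\bibitem{halasipalfy} Z.~Halasi and P.~P.~P\'alfy, \emph{The number of conjugacy classes in pattern groups is not a polynomial function}, J. Group Theory \textbf{14} (2011), 841--854.

\bibitem{higman} G.~Higman, \emph{Enumerating $p$-groups. I. Inequalities}, Proc. London Math. Soc. (3) \textbf{10} (1960), 24--30.

\bibitem{jakobyun} K.~Jakob and Z.~Yun, \emph{Counting absolutely indecomposable $G$-bundles}, arXiv:2412.19116.

\bibitem{klm} D.~Kussin, H.~Lenzing and H.~Meltzer, \emph{Nilpotent operators and weighted projective lines}, J. Reine Angew. Math. \textbf{685} (2013), 33--71.

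\bibitem{letellier} E.~Letellier, \emph{Higgs bundles and indecomposable parabolic bundles over the projective line}, arXiv:1609.04875.

\bibitem{paksoffer} I.~Pak and A.~Soffer, \emph{On Higman's $k(U_n(\FF_q))$ conjecture}, arXiv:1507.00411.

\bibitem{poizat} B.~Poizat, \emph{Une th\'eorie de Galois imaginaire}, J. Symbolic Logic \textbf{48} (1983), 1151--1170.

\bibitem{ribet} K.~A.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Modular functions of one variable V, Lecture Notes in Math. \textbf{601}, Springer, 1977, 17--51.

\bibitem{ringelzhang} C.~M.~Ringel and P.~Zhang, \emph{From submodule categories to preprojective algebras}, Math. Z. \textbf{278} (2014), 55--73.

\bibitem{schiffmann} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. (2) \textbf{183} (2016), 297--362.

\bibitem{simpson1} C.~T.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

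\bibitem{simpson2} \bysame, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 217--281.

\bibitem{simpson3} \bysame, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. \textbf{522}, Amer. Math. Soc., 2010, 183--206.

\bibitem{simpson4} \bysame, \emph{Local systems on proper algebraic $V$-manifolds}, Pure Appl. Math. Q. \textbf{7} (2011), 1675--1759.

\end{thebibliography}
\end{document}
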